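\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=25mm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cl}{\operatorname{cl}}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\title{A Sharp Colourful Tverberg Theorem for All Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a matroid of any rank. A dimension count gives an explicit upper bound $\kappa$ on the number of disjoint independent sets whose images must meet under a continuous map $M\to\R^d$. We show that $p$ such sets exist for every prime $p$ with $\kappa\ge 2p-1$, and that they can be chosen rainbow for any colouring with classes of size less than $p$. The threshold $2p-1$ is best possible. We also show that more than $\kappa-(d+1)^3$ such sets always exist. For a matroid of rank $d+1$ with $b$ disjoint bases, the bound $\sqrt b/4$ of B\'ar\'any, Kalai and Meshulam thus improves to $(1/2-o(1))b$ in all dimensions, and to $b-d(d+1)(d+2)$.
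\end{abstract}

\section{Introduction}

By a theorem of Tverberg \cite{Tv}, any $(k-1)(d+1)+1$ points in $\R^d$ can be split into $k$ parts whose convex hulls meet. Fewer points in sufficiently general position cannot. Let $X$ be a finite simplicial complex and let $d\ge1$. A \emph{Tverberg $k$-tuple} of a map $f:X\to\R^d$ consists of $k$ pairwise disjoint simplices whose images have a common point. As in \cite{BKM}, we write $T(X,d)$ for the largest $k$ such that every affine map has a Tverberg $k$-tuple, and $TT(X,d)$ for the same number with continuous maps. Tverberg's theorem remains true for continuous maps when $k$ is a prime \cite{BSS} or a prime power \cite{Oza}. For other $k$ it fails in high dimensions \cite{Fri,MaW}.

In the colourful versions the vertices are coloured, and the simplices must be \emph{rainbow}, that is, contain no colour twice. Let $p$ be a prime. \v Zivaljevi\'c and Vre\'cica \cite{ZV} found a rainbow Tverberg $p$-tuple when there are $d+1$ colour classes of size $2p-1$, and Sober\'on \cite{Sob} recently showed that size $p$ is enough. Blagojevi\'c, Matschke and Ziegler \cite{BMZ} found one among any $(p-1)(d+1)+1$ vertices, provided that no colour class has more than $p-1$ elements.

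Let $M$ be a matroid on $V$ with rank function $\rho$, regarded as the complex of its independent sets, and let $b(M)$ be the largest number of disjoint bases. B\'ar\'any, Kalai and Meshulam \cite{BKM} proved that $TT(M,d)\ge\sqrt{b(M)}/4$ when $M$ has rank $d+1$. Their proof bounds the connectivity of the deleted joins of $M$, and they conjectured that this connectivity is as large as possible once $b(M)$ is large. Blagojevi\'c, Haase and Ziegler \cite{BHZ} disproved the conjecture, and extended the bound of \cite{BKM} to other ranks.

We allow any rank, and compare $TT(M,d)$ with the following upper bound. For $A\subset V$ put
\[
e_k(A)=k\,(d+1-\rho(A))-d .
\]
Any $k$ disjoint independent sets contain at most $|V\setminus A|+k\rho(A)$ elements, whereas a Tverberg $k$-tuple of a generic affine map needs $(k-1)(d+1)+1$. So $T(M,d)\ge k$ implies
\begin{equation}\label{nec}
|V\setminus A|\ge e_k(A)\qquad\text{for all }A\subset V .
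\end{equation}
The largest $k$ that satisfies \eqref{nec} is
\[
\kappa(M,d)=\min_{\rho(A)\le d}\left\lfloor\frac{|V\setminus A|+d}{d+1-\rho(A)}\right\rfloor .
\]
For a simplex this is the number in Tverberg's theorem. If $M$ has rank $d+1$ then $\kappa(M,d)\ge b(M)$. Our main result says that twice the necessary condition is sufficient, even for rainbow simplices.

\begin{theorem}\label{main}
Let $p$ be a prime and let $M$ be a matroid on $V$ such that
\begin{equation}\label{suf}
|V\setminus A|\ge 2e_p(A)-1\qquad\text{for all }A\subset V .
\end{equation}
Colour $V$ so that no colour is used more than $p-1$ times. Then every continuous map $f:M\to\R^d$ has a Tverberg $p$-tuple of rainbow independent sets.

Condition \eqref{suf} holds whenever $\kappa(M,d)\ge2p-1$, and in particular whenever $M$ has rank $d+1$ and $b(M)\ge2p-1$.
\end{theorem}

When $b(M)$ is large compared with $d$, neither primes nor the factor $2$ are needed.

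\begin{theorem}\label{add}
If $M$ has rank $d+1$ then $TT(M,d)\ge b(M)-d(d+1)(d+2)$.
\end{theorem}

\begin{corollary}\label{both}
For every matroid $M$ and every $d\ge 1$, with $\kappa=\kappa(M,d)$,
\[
\max\Bigl\{\frac{\kappa}{2}-O(\kappa^{0.525}),\ \kappa-(d+1)^3+1\Bigr\}\le TT(M,d)\le T(M,d)\le\kappa .
\]
The implied constant is absolute.
\end{corollary}

For all $k\ge1$ and $0\le m\le\min\{k,d\}$ there is a matroid of rank $d+1$ with $\kappa=k+m$ and $T(M,d)\le k$; see Section \ref{s:col}. Hence $\kappa\ge 2p-1$ cannot be weakened to $\kappa\ge2p-2$ for any prime $p$ and any $d\ge p-1$. The factor $1/2$ in Corollary \ref{both} is therefore optimal, and the additive loss cannot be made smaller than $d$.

Two questions are not settled here. One is the true order of the additive loss, between $d$ and $d^3$. The other is the best constant in terms of $b(M)$ alone for matroids of rank $d+1$. We obtain $1/2$ in all dimensions, and the optimal constant $1$ only when $d=o(b(M)^{1/3})$.

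Section \ref{s:join} replaces the connectivity estimate of \cite{BKM} by an equivariant map. Theorem \ref{main} is deduced from it in Section \ref{s:col}. Section \ref{s:add} proves Theorem \ref{add} by an independent argument that uses Brouwer's theorem and no group action.

\section{Deleted Joins of Matroids}\label{s:join}

Let $X$ be a complex on $V$. The simplices of the \emph{deleted join} $X^{*p}_\Delta$ are the tuples $\sigma=(\sigma_1,\dots,\sigma_p)$ of pairwise disjoint, possibly empty, simplices of $X$. We regard $\sigma$ as a subset of $V\times[p]$. For prime $p$ the cyclic shifts define a free action of $\Z_p$.

The next claim shows that imposing a matroid constraint costs a free complex of small dimension. Mapping a barycentric subdivision into a join is an idea of Sarkaria (see Section 5.7 in \cite{Mat}). What is new is the way the remaining simplices are labelled.

\begin{claim}\label{map}
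Let $M$ be a loopless matroid and $L$ a complex, both on $V$. Let $p$ be a prime and let $N\ge1$. Suppose that every flat $F$ with $p\rho(F)<N$ satisfies
\[
|V\setminus F|\ge 2(N-p\rho(F))-1 .
\]
Then there are a free $\Z_p$-complex $Z$, possibly empty, with $\dim Z\le|V|-N-1$, and a $\Z_p$-map
\[
L^{*p}_\Delta\longrightarrow (M\cap L)^{*p}_\Delta * Z .
\]
\end{claim}

\noindent{\bf Proof:}
Give $V\times[p]$ the structure of the direct sum of $p$ copies of $M$, so that $\rho(\sigma)=\sum_i\rho(\sigma_i)$. For $\sigma\in L^{*p}_\Delta$ let $c(\sigma)$ be the set of elements of $\sigma$ that lie in no circuit contained in $\sigma$. Call $\sigma$ \emph{cyclic} if $c(\sigma)=\emptyset$.

For any chain $\sigma^1\subset\dots\subset\sigma^t$, the set $\bigcup_j c(\sigma^j)$ is independent. Indeed, suppose it contains a circuit $C$, and let $j$ be the largest index for which $C$ meets $c(\sigma^j)$. Then $C\subset\sigma^j$, contrary to the definition of $c(\sigma^j)$. The union also lies in $\sigma^t$, so it is a simplex of $(M\cap L)^{*p}_\Delta$.

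We give each nonempty cyclic $\sigma\in L^{*p}_\Delta$ a label of one of two kinds.
\begin{enumerate}
\item If $\rho(\sigma)\ge N$, or if $\cl(\sigma_1)=\dots=\cl(\sigma_p)$, the label is $\sigma$ itself.
\item Otherwise the label is the tuple of flats $(\cl(\sigma_1),\dots,\cl(\sigma_p))$.
\end{enumerate}
Labels of different kinds are considered different. Let $Z$ be the complex whose simplices are the sets of labels of chains of nonempty cyclic simplices.

No label is fixed by $\Z_p$. Within a simplex of $Z$, labels of the first kind have distinct sizes and labels of the second kind have distinct total ranks. A shift that preserves a simplex would therefore fix its vertices, and so the action on $Z$ is free.

Send the barycentre of a nonempty $\sigma$ to its label if $\sigma$ is cyclic, and to the barycentre of $c(\sigma)$ otherwise. The images of the members of a chain lie in a single simplex of $(M\cap L)^{*p}_\Delta*Z$. So this assignment extends affinely over the barycentric subdivision to a $\Z_p$-map.

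It remains to show that a chain $\emptyset=\sigma^0\subsetneq\sigma^1\subsetneq\dots\subsetneq\sigma^t$ of cyclic simplices carries at most $|V|-N$ labels. Deleting any element of a cyclic set lowers its nullity $|\sigma|-\rho(\sigma)$ by one. Hence the nullity increases strictly along the chain, and
\[
j\le|\sigma^j|-\rho(\sigma^j)\qquad(0\le j\le t).
\]
We consider two cases.

a) If $\rho(\sigma^t)\ge N$ then $t\le|V|-N$, as required.

b) Suppose $\rho(\sigma^t)<N$. Let $u\ge0$ be the last index for which the $p$ parts of $\sigma^u$ have a common closure $F$. Then $p\rho(F)=\rho(\sigma^u)<N$. The parts are disjoint subsets of $F$, so
\[
u\le|F|-p\rho(F).
\]
All later labels are of the second kind. Their total ranks lie strictly between $p\rho(F)$ and $N$, so there are at most $N-1-p\rho(F)$ of them. Altogether the number of labels is at most
\[
|F|-p\rho(F)+N-1-p\rho(F)\le|V|-N ,
\]
by the assumption on $F$. \hfill$\Box$

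\medskip
\noindent{\bf Remark:}
All the flats that occur in the proof are cyclic, that is, unions of circuits. Let $h$ be the length of the longest chain of cyclic flats that starts at $F$. Since there is a unique largest cyclic flat, the number of later labels in case b) is also at most $\max\{ph-1,0\}$. So it is enough that
\[
|V\setminus F|\ge N-p\rho(F)+\max\{ph-1,0\}
\]
for the cyclic flats with $p\rho(F)<N$. For the simplex, the proof below then returns the theorem of \cite{BMZ}. For uniform matroids of rank at least $N/p$, it returns the bound $(p-1)(d+2)+1$ of the generalized van Kampen--Flores theorem \cite{Sar}.

\section{A Colourful Tverberg Theorem for Matroids}\label{s:col}

Let $S^{m(p-1)-1}$ denote the unit sphere in $\{(y_1,\dots,y_p)\in(\R^m)^p:\sum_i y_i=0\}$. Cyclic shifts act freely on it. The \emph{chessboard complex} $C(p,p-1)$ is the $p$-fold deleted join of $p-1$ isolated points. We use the following result of Blagojevi\'c, Matschke and Ziegler \cite{BMZ}, in the form given by Vre\'cica and \v Zivaljevi\'c \cite{VZ}.

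\begin{theorem}\label{deg}
Let $p$ be a prime. The join $C(p,p-1)^{*m}$ is an orientable pseudomanifold of dimension $m(p-1)-1$, and every $\Z_p$-map from it to $S^{m(p-1)-1}$ has degree not divisible by $p$.
\end{theorem}

\begin{corollary}\label{nomap}
Let $L$ be the complex of rainbow subsets of $V$, for a colouring with classes of size at most $p-1$. Then there is no $\Z_p$-map from $L^{*p}_\Delta$ to a free $\Z_p$-complex $Y$ with $\dim Y\le|V|-2$.
\end{corollary}

\noindent{\bf Proof:}
Suppose there are $m$ colours. Add $t=m(p-1)-|V|$ elements so that every class has size $p-1$. This exhibits $C(p,p-1)^{*m}$ as an invariant subcomplex of $L^{*p}_\Delta*[p]^{*t}$. A $\Z_p$-map to $Y$ would therefore give a $\Z_p$-map from $C(p,p-1)^{*m}$ to $Y*[p]^{*t}$. The latter complex is free and has dimension at most $m(p-1)-2$, so it maps equivariantly to $S^{m(p-1)-1}$. The composition has degree $0$, contradicting Theorem \ref{deg}. \hfill$\Box$

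\medskip
\noindent{\bf Proof of Theorem \ref{main}:}
Deleting the loops preserves \eqref{suf}, so we may assume that there are none. Let $L$ be the rainbow complex and put $N=(p-1)(d+1)+1$. Since $e_p(F)=N-p\rho(F)$, condition \eqref{suf} gives the assumption of Claim \ref{map}.

Suppose that $f$ has no Tverberg $p$-tuple in $M\cap L$. As in \cite{BKM}, send a point $t_1x_1+\dots+t_px_p$ of $(M\cap L)^{*p}_\Delta$ to
\[
\bigl((t_1,t_1f(x_1)),\dots,(t_p,t_pf(x_p))\bigr)\in(\R^{d+1})^p .
\]
These $p$ vectors are never all equal. Subtracting their mean and normalizing gives a $\Z_p$-map $(M\cap L)^{*p}_\Delta\to S^{N-2}$. By Claim \ref{map} we obtain a $\Z_p$-map
\[
L^{*p}_\Delta\longrightarrow S^{N-2}*Z .
\]
The target is free and has dimension at most $(N-2)+(|V|-N-1)+1=|V|-2$. This contradicts Corollary \ref{nomap}.

Finally suppose that $\kappa(M,d)\ge2p-1$, and let $c=d+1-\rho(A)$. If $c\le0$ then \eqref{suf} is trivial. If $1\le c\le d+1$ then
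\[
|V\setminus A|\ge(2p-1)c-d\ge 2(pc-d)-1=2e_p(A)-1 . \tag*{$\Box$}
\]

\noindent{\bf Example:}
Let $k\ge1$ and $0\le m\le\min\{k,d\}$. Take disjoint sets $V_0,\dots,V_d$ with $|V_0|=k$ and $|V_i|=k+m$ for $i\ge1$. Let $M$ consist of the sets that meet each $V_i$ at most once. The smallest complement of a flat of corank $c$ has $c(k+m)-m$ elements, so
\[
\kappa(M,d)=\min_{1\le c\le d+1}\Bigl(k+m+\Bigl\lfloor\frac{d-m}{c}\Bigr\rfloor\Bigr)=k+m .
\]
Map $V_0$ to the origin. For $i\ge1$, map $k$ elements of $V_i$ to the $i$-th unit vector and the other $m$ to its negative. Extend affinely.

Suppose the images of $k+1$ disjoint simplices contain a point $y$. If $y_i\neq0$, each simplex has a vertex in $V_i$ with the sign of $y_i$, and there are at most $k$ such vertices. Hence $y=0$. But then each simplex has a vertex in $V_0$, which is again impossible. Thus $T(M,d)\le k$. The choice $k=m=p-1$ shows that the threshold $2p-1$ is best possible.

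\medskip
\noindent{\bf Remark:}
The same factor $2$, with a similar condition on the complements of flats, appears in Keevash's recent proof of the additive basis conjecture \cite{Kee}. That proof is algebraic and concerns vectors over $\mathbb{F}_p$.

\section{Matroids with Many Disjoint Bases}\label{s:add}

Let $M$ have rank $r=d+1$, and let $b=b(M)$. After deleting elements we may assume that $V$ is the union of $b$ disjoint bases. Put
\[
K=dr,\qquad k=b-K(r+1)=b-d(d+1)(d+2),
\]
and assume $k\ge1$. Near each point $y\in\R^d$ we will choose $k$ disjoint bases greedily, taking bases whose images pass close to $y$ whenever we can. We first describe a rule that keeps the unused elements well spread. It rests on the standard uncrossing argument with a strictly concave perturbation of the rank function.

Let $\cU$ be a family of at most $k$ disjoint bases. Put $R=V\setminus\bigcup\cU$ and $n=b-|\cU|$, and let
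\[
\varphi(j)=nj+Kj(r-j).
\]
Since $n\ge K(r+1)$, we have $\varphi(j+1)-\varphi(j)\ge n-Kd\ge2K$ for $0\le j<r$. The \emph{slack} of a flat $F$ is
\[
s_\cU(F)=\varphi(\rho(F))-|R\cap F| .
\]
Call $\cU$ \emph{balanced} if all slacks are nonnegative. The empty family is balanced, because $|F|\le b\rho(F)$. The flats $\emptyset$ and $V$ always have slack $0$. Moreover
\begin{equation}\label{drop}
s_\cU(F)=s_\emptyset(F)-\sum_{B\in\cU}\bigl(\rho(F)-|B\cap F|\bigr),
\end{equation}
and every term of the sum lies between $0$ and $d$.

For a chain $\cF$ of flats $\emptyset=F_0\subsetneq\dots\subsetneq F_m=V$, let $M_\cF=\bigoplus_t(M|F_t)/F_{t-1}$. The bases of $M_\cF$ are the bases $B$ of $M$ with $|B\cap F|=\rho(F)$ for all $F\in\cF$. In particular $M_{\cF'}\subset M_\cF\subset M$ when $\cF\subset\cF'$.

\begin{claim}\label{chain}
Let $\cU$ be balanced. Let $\cF$ be a family of flats of slack less than $K$ that contains $\emptyset$ and $V$. Then $\cF$ is a chain. If $j\ge1$ and $|E|\le jK$, then $R\setminus E$ has rank at least $r+1-j$ in $M_\cF$.
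\end{claim}

\noindent{\bf Proof:}
Let $F,F'$ be incomparable flats of ranks $a,a'$, and let $l=\rho(F\cup F')>\max\{a,a'\}$. Then $\rho(F\cap F')\le a+a'-l$. Applying balance to $\cl(F\cup F')$ and to $F\cap F'$ gives
\[
|R\cap F|+|R\cap F'|\le\varphi(l)+\varphi(a+a'-l)=\varphi(a)+\varphi(a')-2K(l-a)(l-a').
\]
Hence $s_\cU(F)+s_\cU(F')\ge2K$, so $F$ and $F'$ are not both in $\cF$.

Write $\cF=\{F_0,\dots,F_m\}$. Let $H_t$ be the closure of $F_{t-1}\cup((R\setminus E)\cap F_t)$, and put $a_t=\rho(F_t)-\rho(H_t)$. The rank of $R\setminus E$ in $M_\cF$ is $r-\sum_ta_t$. The sets $R\cap(F_t\setminus H_t)$ are disjoint subsets of $E$. If $a_t\ge1$ then
\[
|R\cap(F_t\setminus H_t)|>\varphi(\rho(F_t))-K-\varphi(\rho(H_t))\ge 2Ka_t-K\ge Ka_t .
\]
Therefore $\sum_ta_t<j$. \hfill$\Box$

\medskip
We also need a sequence of covers in general position, of the kind familiar from dimension theory \cite{Ost}. We will repeatedly use Lebesgue's lemma in the following form. For any finite family of compact sets there is a $\delta>0$ such that members which all meet a set of diameter less than $\delta$ have a common point.

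\begin{claim}\label{tiles}
Let $D\subset\R^d$ be a cube and let $\varepsilon>0$. There are finite covers $\cT_1,\dots,\cT_k$ of $D$ by nonempty closed subsets of diameter less than $\varepsilon$, called tiles, with the following properties.
\begin{enumerate}
\item[(i)] If $y\in D$ lies in $m_s$ tiles of $\cT_s$, then $\sum_s(m_s-1)\le d$.
\item[(ii)] For each $T\in\cT_s$, the tiles of $\cT_1,\dots,\cT_{s-1}$ that meet $T$ have a common point.
\end{enumerate}
\end{claim}

\noindent{\bf Proof:}
Construct the covers in order. For $\cT_s$, take a finite set $P_s$ of rational points and small real numbers $\eta_{s,a}$ for $a\in P_s$. The tile of $a$ is the set of $y\in D$ for which $a$ minimizes $|y-a|^2+\eta_{s,a}$ over $P_s$. Empty tiles are discarded. If $P_s$ is dense enough and the numbers are small enough, the tiles are as small as we wish, and Lebesgue's lemma gives (ii).

Choose all the $\eta_{s,a}$, together with $1$, linearly independent over $\mathbb{Q}$. In each $\cT_s$, compare one tile containing $y$ with each of the others. This gives $\sum_s(m_s-1)$ linear equations for $y$. Their coefficients are rational, and their right-hand sides are linearly independent over $\mathbb{Q}$. There can be at most $d$ such equations, which proves (i). \hfill$\Box$

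\medskip
\noindent{\bf Proof of Theorem \ref{add}:}
Let $f:M\to\R^d$ be continuous and let $D$ be a cube containing its image. Choose $\varepsilon>0$ so that simplices whose images all come within $\varepsilon$ of one point have intersecting images. Take the covers of Claim \ref{tiles}.

A \emph{string} is a sequence $(T_1,\dots,T_s)$ of tiles $T_i\in\cT_i$ with a common point. For $T\in\cT_s$, let $N(T)$ be the set of tiles of $\cT_1,\dots,\cT_{s-1}$ that meet $T$. By (ii), choosing one member of $N(T)$ from each of these covers gives a string, which we call a \emph{string below} $T$. By (i) and (ii), $|N(T)|\le s-1+d$. In particular two strings below $T$ differ in at most $d$ places.

\smallskip
\emph{Choosing the bases.} By induction on $s$ we assign a basis $B_T$ to each $T\in\cT_s$, so that the bases along every string are disjoint and form a balanced family. We identify a string with this family.

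Given $T\in\cT_s$, let $U_T=\bigcup_{T'\in N(T)}B_{T'}$. Let $\cF_T$ be the set of flats that have slack less than $d$ for at least one string below $T$. By \eqref{drop} and the preceding paragraph, every string $\cU$ below $T$ satisfies
\begin{equation}\label{near}
s_\cU(F)<d+d^2=K\quad\text{for all }F\in\cF_T,\qquad\Bigl|U_T\setminus\bigcup\cU\Bigr|\le dr=K .
\end{equation}
By Claim \ref{chain} with $j=1$, the family $\cF_T$ is a chain and the restriction
\[
G_T=M_{\cF_T}|(V\setminus U_T)
\]
has rank $r$. If $f(G_T)$ meets $T$, let $B_T$ be a basis of $G_T$ whose image meets $T$. Otherwise call $T$ \emph{free}, and let $B_T$ be any basis of $G_T$.

Consider a string that ends in $T$. Its first $s-1$ tiles form a string below $T$, and their bases are disjoint from $B_T$. Adding $B_T$ does not change the slack of any flat in $\cF_T$. Every other flat had slack at least $d$ and loses at most $d$. So the string is balanced, and the induction continues.

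If some string of length $k$ contains no free tile, then the images of its $k$ disjoint bases all come within $\varepsilon$ of one point. They form a Tverberg $k$-tuple, and we are done. Suppose then that every such string contains a free tile, so that the free tiles cover $D$. We derive a contradiction.

\smallskip
\emph{A map without fixed points.} Triangulate $D$, and for each vertex $u$ choose a free tile $T_u\ni u$. Take the mesh so small that the following two conditions hold.
\begin{itemize}
\item For each simplex $\tau$, the tiles $T_u$ with $u\in\tau$ have a common point.
\item The mesh is smaller than the distance from $T$ to $f(G_T)$, for every free tile $T$.
\end{itemize}
For a simplex $\tau$ with $|\tau|$ vertices put
\[
\cF_\tau=\bigcup_{u\in\tau}\cF_{T_u},\qquad U_\tau=\bigcup_{u\in\tau}U_{T_u}.
\]
Let $\cU$ be a string of length $k$ through a common point of the tiles $T_u$, $u\in\tau$. For each $u\in\tau$, some initial segment of $\cU$ is a string below $T_u$. Slacks do not increase along a string. So \eqref{near} shows that every flat of $\cF_\tau$ has $s_\cU(F)<K$, and that $|U_\tau\setminus\bigcup\cU|\le|\tau|K$.

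By Claim \ref{chain}, $\cF_\tau$ is a chain and
\[
G_\tau=M_{\cF_\tau}|(V\setminus U_\tau)
\]
has rank at least $d+2-|\tau|$. A matroid of rank $j$ is $(j-2)$-connected \cite{Bj}, so $G_\tau$ is $(d-|\tau|)$-connected. Also $G_{\tau'}\subset G_\tau\subset G_{T_u}$ whenever $u\in\tau\subset\tau'$.

A simplex $\tau_0\subsetneq\dots\subsetneq\tau_i$ of the barycentric subdivision has dimension $i\le d+1-|\tau_0|$. By induction on $i$ we can therefore define a continuous map $g:D\to M$ that sends each such simplex into $G_{\tau_0}$.

Let $y$ lie in this simplex and let $u\in\tau_0$. Then $y$ is within the mesh of $u\in T_u$, while $f(g(y))\in f(G_{T_u})$. Hence $f(g(y))\ne y$. So $f\circ g:D\to D$ has no fixed point, which contradicts Brouwer's theorem. \hfill$\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{both}:}
The upper bound is \eqref{nec}. For large $x$ there is a prime between $x-x^{0.525}$ and $x$ \cite{BHP}. Taking $x=(\kappa+1)/2$ and applying Theorem \ref{main}, with all colours distinct, gives the first lower bound.

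For the second we may assume $\kappa>d$. Every $A$ with $\rho(A)\le d$ then satisfies
\[
|V\setminus A|\ge(\kappa-d)(d+1-\rho(A)).
\]
In particular $\rho(V)\ge d+1$. By Edmonds' base packing theorem \cite{Ed}, this inequality means that the truncation of $M$ to rank $d+1$ has $\kappa-d$ disjoint bases. Applying Theorem \ref{add} to the truncation gives
\[
TT(M,d)\ge\kappa-d-d(d+1)(d+2)=\kappa-(d+1)^3+1 . \tag*{$\Box$}
\]

\begin{thebibliography}{99}
\bibitem{BHP} R. C. Baker, G. Harman and J. Pintz, The difference between consecutive primes, II, Proc. London Math. Soc. 83 (2001), 532--562.
\bibitem{BKM} I. B\'ar\'any, G. Kalai and R. Meshulam, A Tverberg type theorem for matroids, in: A Journey Through Discrete Mathematics, Springer, 2017, 115--121.
\bibitem{BSS} I. B\'ar\'any, S. B. Shlosman and A. Sz\H ucs, On a topological generalization of a theorem of Tverberg, J. London Math. Soc. 23 (1981), 158--164.
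\bibitem{Bj} A. Bj\"orner, The homology and shellability of matroids and geometric lattices, in: Matroid Applications, Cambridge University Press, 1992, 226--283.
\bibitem{BHZ} P. V. M. Blagojevi\'c, A. Haase and G. M. Ziegler, Tverberg-type theorems for matroids: A counterexample and a proof, arXiv:1705.03624.
\bibitem{BMZ} P. V. M. Blagojevi\'c, B. Matschke and G. M. Ziegler, Optimal bounds for the colored Tverberg problem, J. Eur. Math. Soc. 17 (2015), 739--754.
\bibitem{Ed} J. Edmonds, Lehman's switching game and a theorem of Tutte and Nash-Williams, J. Res. Nat. Bur. Standards 69B (1965), 73--77.
\bibitem{Fri} F. Frick, Counterexamples to the topological Tverberg conjecture, arXiv:1502.00947.
\bibitem{Kee} P. Keevash, A proof of the Additive Basis Conjecture, arXiv:2612.28575.
\bibitem{MaW} I. Mabillard and U. Wagner, Eliminating higher-multiplicity intersections, I. A Whitney trick for Tverberg-type problems, arXiv:1508.02349.
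\bibitem{Mat} J. Matou\v sek, Using the Borsuk--Ulam Theorem, Springer, 2003.
\bibitem{Ost} P. A. Ostrand, Dimension of metric spaces and Hilbert's problem 13, Bull. Amer. Math. Soc. 71 (1965), 619--622.
\bibitem{Oza} M. \"Ozaydin, Equivariant maps for the symmetric group, preprint, 1987.
\bibitem{Sar} K. S. Sarkaria, A generalized van Kampen--Flores theorem, Proc. Amer. Math. Soc. 111 (1991), 559--565.
\bibitem{Sob} P. Sober\'on, The topological B\'ar\'any--Larman conjecture for prime numbers, arXiv:2609.37876.
\bibitem{Tv} H. Tverberg, A generalization of Radon's theorem, J. London Math. Soc. 41 (1966), 123--128.
\bibitem{VZ} S. T. Vre\'cica and R. T. \v Zivaljevi\'c, Chessboard complexes indomitable, J. Combin. Theory Ser. A 118 (2011), 2157--2166.
\bibitem{ZV} R. T. \v Zivaljevi\'c and S. T. Vre\'cica, The colored Tverberg's problem and complexes of injective functions, J. Combin. Theory Ser. A 61 (1992), 309--318.
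\end{thebibliography}

\end{document}
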